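# Kinetic structure of weak magnetohydrodynamic shocks: positive profiles for the Vlasov–Maxwell–Landau system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak oblique fast and slow shocks of ideal magnetohydrodynamics (MHD), written in the de Hoffmann–Teller frame, have a kinetic structure. Their end states are joined by a steady solution of the Vlasov–Maxwell–Landau system with Coulomb collisions. Any number of species, with arbitrary masses and charges, is allowed. The profile is positive and locally unique up to translation. As a special case we obtain travelling shocks for the Vlasov–Poisson–Landau system. We also prove positivity of the known shock profile of the field-free Landau equation.

## 1. Introduction

### 1.1 The problem

Consider species $a=1,\dots,S$, $S\ge2$, with masses $m_a>0$ and charges $q_a\neq0$. A steady plane layer with electric field $E(x)e_1$ and magnetic field $B(x)$ obeys

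$$
\begin{gathered}
v_1\partial_xF_a+\frac{q_a}{m_a}(Ee_1+v\times B)\cdot\nabla F_a=Q(F,F)_a,\\
E'=\rho[F],\qquad e_1\times B'=j[F],\qquad B_1'=0 .
\end{gathered}\tag{1.1}
$$

Here $x\in\mathbb R$, $v\in\mathbb R^3$, $\nabla=\nabla_v$, and $(\rho,j)[F]=\sum_aq_a\int(1,v)F_a\,dv$. The Landau–Coulomb operator is

$$
Q(G,F)_a=\nabla\cdot\big(\mathsf D_a[G]\nabla F_a-\mathsf d_a[G]F_a\big),
$$

$$
\mathsf D_a[G]=\sum_{a'}\frac{c_{aa'}}{m_a^2}\,\Phi*G_{a'},\qquad
\mathsf d_a[G]=\sum_{a'}\frac{c_{aa'}}{m_am_{a'}}\,(\nabla\cdot\Phi)*G_{a'},
$$

where $\Phi(y)=|y|^{-3}(|y|^2I-y\otimes y)$ and $c_{aa'}=c_{a'a}>0$.

The shock structure problem asks for a solution of (1.1) joining the two sides of an MHD shock. Kinetic plasma shocks have been studied formally and numerically since the 1950s [Ti, KSCT].

### 1.2 Previous results

**Kinetic equations without fields.** Weak Boltzmann shock profiles are due to Nicolaenko–Thurber [NT] and Caflisch–Nicolaenko [CN]; see also Métivier–Zumbrun [MZ]. Liu–Yu [LY] proved positivity for hard spheres through dynamical stability. Albritton–Bedrossian–Novack [ABN] constructed weak profiles for the one-species Landau–Coulomb equation; their theorem does not assert positivity. Wynter [Wy] treated non-cutoff Boltzmann kernels, and Duan–Li–Zhang [DLZ2] treated neutral binary mixtures with cutoff.

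**Kinetic equations with fields.** Li–Wang–Yang–Zhong [LWYZ] proved stability of shocks for the symmetric bipolar Vlasov–Poisson–Boltzmann system. There the profile is the neutral Boltzmann profile and carries no field. Rarefaction waves were treated by Duan–Liu [DL] for unequal masses, and by Wang–Xu–Yang–Zhong [WXYZ] in a hydrodynamic limit of the Vlasov–Maxwell–Landau system.

**Fluid models.** Profiles with fields are known for dissipative MHD and related models [Ge, CS, He], and for Navier–Stokes–Poisson systems [DLZ1, DLi, LiY].

To my knowledge, no shock profile with a nontrivial self-consistent field has been constructed for a Boltzmann or Landau collision operator, even in the electrostatic case.

### 1.3 End states

Fix $B_1\in\mathbb R$. A *state* consists of densities $n_a>0$ with $\sum q_an_a=0$, a temperature $T>0$, and a velocity $u$ with $u_1>0$. It gives the constant solution

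$$
M_a=n_a\Big(\frac{m_a}{2\pi T}\Big)^{3/2}e^{-m_a|v-u|^2/2T},\qquad E=0,\qquad B=\frac{B_1}{u_1}u .
$$

Put $\varrho=\sum m_an_a$ and $p=T\sum n_a$, and let $\perp$ denote components orthogonal to $e_1$. The Rankine–Hugoniot conditions say that two states have the same fluxes

$$
n_au_1,\qquad \varrho u_1^2+p+\tfrac12|B_\perp|^2,\qquad \varrho u_1u_\perp-B_1B_\perp,\qquad \mathcal E=u_1\big(\tfrac12\varrho|u|^2+\tfrac52p\big).\tag{1.2}
$$

These are the jump conditions of ideal MHD in the de Hoffmann–Teller frame [dHT], where the shock is at rest and $u\parallel B$. Every MHD shock with $B_1\ne0$ has such a frame.

Call a state *sonic* if

$$
\big(\varrho u_1^2-\tfrac53p\big)\big(\varrho u_1^2-B_1^2\big)=\varrho u_1^2|B_\perp|^2,\qquad \varrho u_1^2\ne B_1^2 .\tag{1.3}
$$

Thus $u_1$ is the fast or the slow magnetosonic speed, and differs from the Alfvén speed.

Fix a sonic state $(n^0,u^0,T^0)$, with Maxwellian $\mu$ and field $B^0$. We may take $T^0=1$: divide $m_a$ by $T^0$, divide $q_a,E,B$ by $\sqrt{T^0}$, and divide $c_{aa'}$ by $(T^0)^2$.

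The nearby states that share all its fluxes except $\mathcal E$ form a curve, parametrized by $t=u_1$ near $t_0=u_1^0$. With $\mathfrak m=\varrho^0t_0$ and $t_A=B_1^2/\mathfrak m\neq t_0$, the curve is

$$
n_a=\frac{n_a^0t_0}{t},\qquad \frac{u_\perp}{t}=\frac{u^0_\perp}{t_0}\,\frac{t_0-t_A}{t-t_A},\qquad p+\mathfrak mt+\tfrac12|B_\perp|^2=\text{const}.\tag{1.4}
$$

Differentiation in $t$ gives

$$
\dot p=-\mathfrak m+\frac{|B_\perp|^2}{t-t_A},\qquad \ddot p=-\frac{3|B_\perp|^2}{(t-t_A)^2},\qquad \dot{\mathcal E}=\tfrac52p+\tfrac32t\dot p .
$$

Condition (1.3) says exactly that $\dot{\mathcal E}(t_0)=0$. Hence at $t_0$ we have $\dot p=-5p/(3t_0)$ and

$$
\ddot{\mathcal E}=4\dot p+\tfrac32t_0\ddot p<0,\qquad \dot T=-\frac2{3t_0}.\tag{1.5}
$$

For small $\epsilon>0$ there are therefore unique $t_\pm=t_0\mp\epsilon+O(\epsilon^2)$ with $t_--t_+=2\epsilon$ and $\mathcal E(t_-)=\mathcal E(t_+)$. The corresponding states $(M_\pm,B_\pm)$ form a compressive MHD shock.

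### 1.4 Norms

From now on $u=u^0$, $\xi=v-u$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Define a matrix $\sigma$ and a Hilbert space $H_\sigma$ by

$$
\sigma y\cdot y=\langle\xi\rangle^{-3}\big(|y|^2+|\xi\times y|^2\big),\qquad |f|_\sigma^2=\int\sigma\nabla f\cdot\nabla\bar f+\langle\xi\rangle^{-1}|f|^2\,dv .
$$

The space $C_c^\infty$ is dense in $H_\sigma$. A small $\theta_*\in(0,\frac12)$ will be fixed in Lemma 2. Put

$$
w_{\theta,a}=e^{\theta m_a|v|^2/2}\quad(0<\theta\le\theta_*),\qquad w_{\theta,a}=e^{\theta m_a|\xi|^2/2}\quad(\theta_*<\theta<1).
$$

Let $Y_\theta=\{g:w_\theta g\in H_\sigma\}$ and $Y_\theta^*=\{h:w_\theta h\in H_\sigma^*\}$, componentwise, with norms $\|\cdot\|_\theta$ and $\|\cdot\|_{\theta,*}$. We use the same symbols for triples $(g,E,b)$ with $b\perp e_1$, adding $|E|^2+|b|^2$ to the squared norm.

Let $X=\kappa\epsilon x$, where $\kappa>0$ is defined in (4.3). Spatial $L^2$ norms are taken with respect to $dX$. For a fixed integer $N\ge2$, set

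$$
\|W\|_{\mathcal X_\theta}=\sum_{l=0}^N\|\partial_X^lW\|_{L^2Y_{\theta/2^l}}+\|XW\|_{L^2Y_{\theta/2}} .
$$

Define $\mathcal X^*_\theta$ in the same way from the spaces $Y^*$. Write $\|\cdot\|_{\mathcal X}$ for the scalar version.

A *solution* of (1.1) has $F\in C^1(\mathbb R;Y_\theta)$ for some $\theta>0$ and $E,B\in C^1$. It satisfies the equations for every $x$, in the sense of distributions in $v$.

### 1.5 Results

**Theorem.** Fix a sonic state and $N\ge2$. There are $\epsilon_0,\delta_0,C>0$ such that the following holds for $0<\epsilon<\epsilon_0$. Put

$$
(\bar F,\bar B)=\frac{1-\tanh X}{2}(M_-,B_-)+\frac{1+\tanh X}{2}(M_+,B_+).
$$

1. **Existence.** System (1.1) has a solution with
$$\|(F-\bar F,\,E,\,B-\bar B)\|_{\mathcal X_{\theta_*}}\le C\epsilon^2 .$$
In particular, $(F,E,B)\to(M_\pm,0,B_\pm)$ as $x\to\pm\infty$. Also $|E|\le C\epsilon^2$, $|\rho[F]|\le C\epsilon^3$ and $\int|E|\,dx\le C\epsilon$.
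2. **Uniqueness.** Every solution for which this norm is at most $\delta_0\epsilon$ is a translate of it.
3. **Positivity.** Each $F_a$ is positive almost everywhere.

The constants are locally uniform in the sonic state.

Away from the Alfvén speed, two nearby states with equal fluxes lie on one curve (1.4). By Rolle's theorem there is a sonic state between them. So the theorem covers all sufficiently weak compressive shocks near any sonic state. If $B^0_\perp\neq0$, the magnetic field changes at leading order:

$$B_+-B_-=\frac{2\epsilon B_\perp^0}{t_0-t_A}+O(\epsilon^2).$$

**Corollary A.** For arbitrary masses and charges, every sufficiently weak compressive shock of the quasineutral Euler equations, in any Galilean frame, has a positive travelling profile solving the multispecies Vlasov–Poisson–Landau system.

**Corollary B.** The weak Landau shock profile of [ABN] is positive almost everywhere.

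The Vlasov–Maxwell system is not Galilean invariant, so the choice of frame is a hypothesis of the theorem. Exactly perpendicular shocks, large amplitudes and dynamical stability are not treated.

### 1.6 Method

The starting point is the idea of Duan–Liu [DL]. One makes the macro–micro decomposition about a multispecies Maxwellian with a *common* velocity and temperature. Relative drifts are then microscopic and are damped by collisions. The separate momentum balances of the species pass this damping on to the field. Lemma 5 is a steady, magnetized version of this mechanism, uniform in the spatial frequency.

Coulomb collisions are too weak at high speed to control the Lorentz force perturbatively. Each step of our iteration therefore has two parts. We first solve a constant-coefficient problem and lose velocity decay. We then recover the decay from an equation that is local in $v$, using the conserved particle energy as a weight.

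Other borrowed devices are the ansatz of Mott-Smith [MS], a projection on the slow mode in the spirit of [CN], a splitting of the Landau operator as in Carrapatoso–Mischler [CM], and Guo's exponential weight in the potential [G2]. The positivity proof combines the ideas of Kato's inequality and Moser's logarithmic estimate.

## 2. Collision and transport estimates

Let $\theta'<\theta$. The ratio $w_{\theta'}/w_\theta$ is a decaying Gaussian, so:

- $Y_\theta\subset Y_{\theta'}$ and $Y_\theta^*\subset Y^*_{\theta'}$.
- Differential operators in $v$ of order at most one, with polynomial coefficients, map $Y_\theta$ boundedly to $Y^*_{\theta'}$.

Polynomial moments are continuous on all these spaces. Put $[G]=\sum_a\|\langle\xi\rangle^{10}G_a\|_{L^4}$. By Rellich's theorem, bounded sets of $Y_\theta$ are precompact for the norm $[\,\cdot\,]$.

**Lemma 1.** We have

$$
-C[G]\sigma\le\mathsf D_a[G]\le C[G]\sigma,\qquad |\mathsf d_a[G]|\le C[G]\langle\xi\rangle^{-2},\qquad \mathsf D_a[\mu]\ge c\sigma,
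$$

and, for $0<\theta<1$,

$$\|Q(G,F)\|_{\theta,*}\le C[G]\,\|F\|_\theta.\tag{2.1}$$

*Proof.* Let $\zeta=\xi-\xi_*$, so that $\Phi(\zeta)y\cdot y=|\zeta\times y|^2/|\zeta|^3$. Use $|\zeta\times y|\le|\zeta||y|$ when $|\zeta|\le1$, and $|\zeta\times y|\le|\xi\times y|+|\xi_*||y|$ otherwise. This gives

$$
0\le\Phi(\zeta)\le C(1+|\zeta|^{-1})\langle\xi_*\rangle^5\sigma(\xi).
$$

Also $|\nabla\cdot\Phi(\zeta)|=2|\zeta|^{-2}\le C(1+|\zeta|^{-2})\langle\xi_*\rangle^2\langle\xi\rangle^{-2}$. Since $|\zeta|^{-2}\in L^{4/3}_{\rm loc}$, Hölder's inequality gives the upper bounds. For the lower bound, average $\Phi(\zeta)y\cdot y\ge c\langle\xi\rangle^{-3}|\zeta\times y|^2$ over $|\xi_*|\le1$.

For one species, let $P_\theta=\nabla\log w_\theta$ and $f_1=w_\theta F$. Then $\sigma P_\theta\cdot P_\theta\le C\theta^2\langle\xi\rangle^{-1}$, and

$$
\int Q(G,F)\,w_\theta f=-\int\big(\mathsf D[G](\nabla f_1-P_\theta f_1)-\mathsf d[G]f_1\big)\cdot(\nabla f+P_\theta f).
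$$

As $\langle\xi\rangle^{-2}|y|\le\langle\xi\rangle^{-1/2}(\sigma y\cdot y)^{1/2}$, this is bounded by $C[G]|f_1|_\sigma|f|_\sigma$. ∎

Let $Lg=-Q(\mu,g)-Q(g,\mu)$ and $\langle h,g\rangle=\sum_a\int h_a\bar g_a/\mu_a$. This pairing is the duality between $Y^*_{1/2}$ and $Y_{1/2}$. The *collision invariants* are

$$\psi_a=\alpha_a+m_a\eta\cdot v+\tfrac12\tau m_a|v|^2,\tag{2.2}$$

with $\eta$ and $\tau$ common to all species. They satisfy $\sum\int\psi_aQ(g,g)_a=0$. We write $g=\psi\mu+g^\perp$ for the orthogonal macro–micro decomposition.

Split $L=\mathcal B-\mathcal K$, where

$$
\mathcal Bg=-Q(\mu,g)+\Lambda1_{|\xi|\le\Lambda}\,g,\qquad \mathcal Kg=Q(g,\mu)+\Lambda1_{|\xi|\le\Lambda}\,g .
$$

By (2.1), $\mathcal B:Y_\theta\to Y^*_\theta$ is bounded, and

$$\|\mathcal Kg\|_{\theta,*}\le C_\theta[g]\qquad\text{for every }\theta\in(0,1).\tag{2.3}$$

Put $\underline\theta=2^{-N-3}\theta_*$ and $I=[\underline\theta,1-\underline\theta]$.

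**Lemma 2.** If $\theta_*$ is small and $\Lambda$ is then large, we have

$$\operatorname{Re}\int(\mathcal Bg)_a\,w_{\theta,a}^2\bar g_a\ge c|w_{\theta,a}g_a|_\sigma^2\qquad(\theta\in I),\tag{2.4}$$

$$\langle Lg,g\rangle\ge c\|g^\perp\|_{1/2}^2.\tag{2.5}$$

*Proof.* Drop the index $a$ and write $\mathsf D,\mathsf d$ for the coefficients at $\mu$. From $\Phi(y)y=0$ we get $\mathsf d=-m\mathsf D\xi$. From $\nabla\cdot\nabla\cdot\Phi=-8\pi\delta$ we see that $\nabla\cdot\mathsf d$ has Gaussian decay. With $f=w_\theta g$, integration by parts gives

$$
-\operatorname{Re}\int Q(\mu,g)w_\theta^2\bar g=\int\mathsf D\nabla f\cdot\nabla\bar f+\Big(\mathsf D(m\xi-P_\theta)\cdot P_\theta+\tfrac12\nabla\cdot\mathsf d\Big)|f|^2 .
$$

For $\theta>\theta_*$, the first term in parentheses equals $\theta(1-\theta)m^2\mathsf D\xi\cdot\xi$. For $\theta\le\theta_*$ and $|\xi|\ge1$, it equals

$$
\theta m^2\mathsf D\xi\cdot\xi-\theta m\,\mathsf d\cdot u-\mathsf DP_\theta\cdot P_\theta\ \ge\ (c\theta-C\theta^2)\langle\xi\rangle^{-1}-C\theta\langle\xi\rangle^{-2}.
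$$

Take $\theta_*$ small. In both cases the parenthesis is then bounded below, and is at least $c'\langle\xi\rangle^{-1}$ outside a ball, uniformly for $\theta\in I$. A large $\Lambda$ gives (2.4).

The operator $L$ is symmetric, and

$$
\langle Lg,g\rangle=\frac12\sum_{a,a'}c_{aa'}\iint\mu_a(v)\mu_{a'}(v_*)\left|\Phi^{1/2}(v-v_*)\Big(\frac{\nabla(g_a/\mu_a)(v)}{m_a}-\frac{\nabla(g_{a'}/\mu_{a'})(v_*)}{m_{a'}}\Big)\right|^2.\tag{2.6}
$$

It is classical that the term $a=a'$ vanishes exactly when $g_a/\mu_a\in\operatorname{span}\{1,v,|v|^2\}$ [G1]. So a null vector has the form (2.2), with coefficients $\eta_a,\tau_a$ that may depend on $a$. The cross terms require

$$\eta_a-\eta_{a'}+(\tau_a-\tau_{a'})v_*\ \parallel\ v-v_*\qquad\text{for all }v,v_* .$$

Hence the coefficients are common, and $\ker L=\{\psi\mu\}$.

By (2.3) and (2.4), $\|g\|_{1/2}^2\le C\langle Lg,g\rangle+C[g]^2$. Suppose (2.5) fails. Then there are microscopic unit vectors $g_n$ with $\langle Lg_n,g_n\rangle\to0$. By compactness, a subsequence converges weakly to a nonzero limit. This limit is microscopic and lies in $\ker L$, a contradiction. ∎

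For a field perturbation $(E,b)$, where $B=B^0+b$, put

$$
\Omega=\frac{q_a}{m_a}(v\times B^0)\cdot\nabla,\qquad \mathcal V=\frac{q_a}{m_a}(Ee_1+v\times b)\cdot\nabla,\qquad \mathcal T_0=v_1\partial_x+\Omega .
$$

Since $B^0\parallel u$, the operator $\Omega$ annihilates both $|v|^2$ and $|\xi|^2$.

**Lemma 3.**

(a) For $\theta\in I$ and $k\in\mathbb R$, the operators $ikv_1\pm\Omega+\mathcal B$ have inverses $Y^*_\theta\to Y_\theta$, bounded uniformly in $k$.

(b) Suppose $|E|,|b|\le1$ and $\int|E|\,dx\le1$. For $\theta\in[\underline\theta,\theta_*]$, the operator $\mathcal T_0+\mathcal V+\mathcal B$ has an inverse $L^2Y^*_\theta\to L^2Y_\theta$ of norm at most $C$.

(c) Suppose also $\|\partial_X(E,b)\|_{H^{N-1}}\le1$ and $\epsilon\le1$. For $\theta\in\{\theta_*,\theta_*/2\}$, this inverse maps $\mathcal X^*_\theta\to\mathcal X_\theta$ with norm at most $C$.

*Proof.* (b) Let $\phi=-\int_{-\infty}^xE$, so $|\phi|\le1$. The vector field $\mathcal T=\mathcal T_0+\mathcal V$ is divergence free and annihilates $\frac12m_a|v|^2+q_a\phi$. For $f=e^{\theta q\phi}w_\theta g$, the equation $(\mathcal T+\mathcal B)g=h$ therefore reads

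$$\mathcal Tf+w_\theta\mathcal Bw_\theta^{-1}f=e^{\theta q\phi}w_\theta h .$$

For each fixed test function in $C_c^\infty$, the weak form is continuous in $f\in L^2H_\sigma$. By (2.4) it is coercive on $C_c^\infty$ for the norm of $L^2H_\sigma$. These are the two hypotheses of Lions's version of the Lax–Milgram lemma [Lio], which gives a solution with the stated bound.

For uniqueness it suffices to show that $\iint f\,\mathcal Tf=0$ whenever $f\in L^2H_\sigma$ and $\mathcal Tf\in L^2H_\sigma^*$. Let $\zeta_R=\zeta(|v|/R)$ be a standard cutoff. Mollification in $x$ justifies

$$\iint\zeta_R^2f\,\mathcal Tf=-\iint f^2\zeta_R\,\mathcal T\zeta_R .$$

The magnetic term annihilates $\zeta_R$, so $|\mathcal T\zeta_R|\le C\langle\xi\rangle^{-1}1_{|v|\ge R}$. The right side thus tends to zero, while $\zeta_R^2f\to f$ in $L^2H_\sigma$.

(a) Repeat this argument without the variable $x$, taking real parts. It applies to all $\theta\in I$ because $\Omega w_\theta=0$.

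(c) Differentiating $l$ times in $X$ produces the extra sources $(\partial_X^i\mathcal V)\partial_X^{l-i}g$ with $1\le i\le l$. We bound them in $L^2Y^*_{\theta/2^l}$ by induction on $l$.

- If $i\le N-1$, then $\partial_X^i(E,b)\in L^\infty$ and $\partial_X^{l-i}g\in L^2Y_{\theta/2^{l-1}}$.
- If $i=l=N$, then $\partial_X^N(E,b)\in L^2$ and $g\in L^\infty Y_{\theta/2}$, and $\theta/2>\theta/2^N$.

Now apply (b), using difference quotients to justify each differentiation.

Multiplying the equation by a Lipschitz truncation of $X$ produces an extra source that is a bounded multiple of $\kappa\epsilon v_1g\in L^2Y^*_{\theta/2}$. Apply (b) and remove the truncation. ∎

## 3. A symmetric form of the equations

Extend the pairing to triples $U=(g,E,b)$ by adding the Euclidean products of the field components. Let $J[g]=j[g]-u\rho[g]$, and define

$$
\mathbb AU=(v_1g,\ u_1E,\ -u_1b),
$$

$$
\mathbb LU=\Big(Lg+\Omega g-q\,(Ee_1+u\times b)\cdot\xi\,\mu,\quad J_1[g],\quad (J[g]\times u)_\perp\Big).
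$$

The operator $\mathbb A$ is symmetric. The operator $\mathbb L-\operatorname{diag}(L,0,0)$ is formally skew, because $(u\times b)\cdot J=b\cdot(J\times u)$. So the formal adjoint $\mathbb L^\dagger$ is obtained from $\mathbb L$ by reversing all charges.

For $\psi$ as in (2.2), put

$$
b_\psi=\frac{B_1}{u_1}\Big(\eta-\frac{\eta_1}{u_1}u\Big),\qquad n_\psi=(\psi\mu,0,b_\psi),\qquad \mathcal N=\{n_\psi\}.
$$

We have $\Omega(\psi\mu)=q\,\xi\cdot(B^0\times\eta)\mu=q\,\xi\cdot(u\times b_\psi)\mu$. Neutrality gives $J[\psi\mu]=0$. Hence $\mathbb L\mathcal N=\mathbb L^\dagger\mathcal N=0$.

The total flux associated with $\psi$ is

$$
\mathcal F_\psi=\sum_a\int v_1\psi_aF_a+\tfrac12\eta_1\big(|B_\perp|^2-E^2\big)-B_1\eta\cdot B_\perp .
$$

We choose the unknown so that this flux becomes linear. The form $\sum\int v_1^2\psi_a\tilde\psi_a\mu_a$ is positive definite on collision invariants. This has two consequences.

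- There is a unique $g_*$ of the form $v_1\tilde\psi\mu$ such that $\sum\int v_1\psi_ag_{*a}=\eta_1$ for all $\psi$.
- For each $h$ there is a unique $\Pi h$ of the form $v_1^2\tilde\psi\mu$ with the same $\psi$-moments as $h$.

Define $U=(g,E,b)$ by

$$
F=\mu+g^\sharp,\qquad B=B^0+b,\qquad g^\sharp=g+\varpi g_*,\qquad \varpi=\tfrac12\big(E^2-|b|^2\big).
$$

Expanding $\mathcal F_\psi$ about its value $\mathcal F^0_\psi$ at the sonic state gives

$$
\mathcal F_\psi-\mathcal F^0_\psi=\sum_a\int v_1\psi_ag_a+\eta_1B^0\cdot b-B_1\eta\cdot b=\langle\mathbb AU,n_\psi\rangle.\tag{3.1}
$$

Write $\mathcal V_U$ for the operator $\mathcal V$ built from the fields of $U$, and set

$$
\Gamma(U)=Q(g^\sharp,g^\sharp)-\mathcal V_Ug^\sharp,\qquad 
\mathcal H(U)=\big(\Gamma(U)-\Pi\Gamma(U),0,0\big)-\varpi\,\mathbb L(g_*,0,0).
$$

Then $\mathcal H(U)\perp\mathcal N$ for every $U$. The map $\mathcal H$ is a polynomial with terms of degree two, three and four. Let $\mathcal H_2(\cdot,\cdot)$ be the symmetric bilinear map giving its quadratic part.

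Let $U(t)$ be the curve (1.4) in these variables. It is smooth in $Y_{1/2}$, and $U(t_0)=0$.

**Lemma 4.** A solution of (1.1) satisfies

$$\mathbb AU'+\mathbb LU=\mathcal H(U).\tag{3.2}$$

Conversely, a solution of (3.2) that tends to some $U(t)$ as $x\to-\infty$ solves (1.1).

*Proof.* Write $\rho=\rho[F]$ and $j=j[F]$. The field components of (3.2) are

$$u_1(E'-\rho)+j_1=0,\qquad u_1b'=(j\times u)_\perp .$$

Together with $j_1=0$, they are equivalent to the field equations in (1.1). For a solution of (3.2), the fluxes (3.1) are constant in $x$. The choice $\psi_a=q_a$ shows that $j_1$ is constant, so $j_1=0$ by the limit at $-\infty$. In both directions we may therefore assume the field equations.

These give $\rho Ee_1+j\times b=\varpi'e_1$. Hence

$$\sum_a\int\psi_a\Gamma(U)_a=\eta\cdot(\rho Ee_1+j\times b)+\tau Ej_1=\eta_1\varpi',$$

which means $\Pi\Gamma(U)=\varpi'v_1g_*$. Since $\mathcal V_U\mu=-q(Ee_1+u\times b)\cdot\xi\mu$, the kinetic component of (3.2) becomes

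$$(\mathcal T_0+L)g^\sharp+\mathcal V_U\mu=\Gamma(U).$$

This is the kinetic equation in (1.1). ∎

Let $r=\dot U(t_0)$. Differentiating the formulas for $M$ and $B$ in §1.3 shows that $\mathcal N$ is the tangent space to the family of states with the neutrality constraint dropped. In this identification $\tau$ is the variation of $T$. So $r\in\mathcal N$, and by (1.5) its coefficient $\tau$ is $\tau_r=-2/(3t_0)$.

By (3.1), the numbers $\langle\mathbb An,n_\psi\rangle$, for $n\in\mathcal N$, are the differentials of the fluxes (1.2). As in (1.4), the non-energy fluxes and $u_1$ are local coordinates on this family. Since $\dot{\mathcal E}(t_0)=0$, we obtain

$$\{n\in\mathcal N:\ \mathbb An\perp\mathcal N\}=\operatorname{span}\{r\}.\tag{3.3}$$

Along the curve, (3.1) reads

$$\langle\mathbb AU(t),n_\psi\rangle=\tau\big(\mathcal E(t)-\mathcal E(t_0)\big).\tag{3.4}$$

## 4. The linear problem

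**Lemma 5 (macro–micro estimate).** Let $\mathcal M$ be a continuous linear map from $Y_{1/2}$ to a finite-dimensional space, injective on $\mathcal N$. Suppose $k\in\mathbb R$, $W\in Y_{1/2}$, and $H=(ik\mathbb A+\mathbb L)W\in Y^*_{1/2}$. Then

$$\|W\|_{1/2}\le C\big(\|H\|_{1/2,*}+|\mathcal MW|\big),$$

with $C$ independent of $k$. The same holds for $\mathbb L^\dagger$.

*Proof.* Omit the index $1/2$. Write $W=(\psi\mu+g^\perp,E,b)$ and $s=\|g^\perp\|+\|H\|_*$. Take the real part of $\langle H,W\rangle$. The skew terms drop out, by the cutoff argument of Lemma 3. Then (2.5) gives

$$s^2\le C\|H\|_*\|W\|+C\|H\|_*^2.\tag{4.1}$$

Let $\mathsf e=Ee_1+u\times(b-b_\psi)$, and let $h$ be the kinetic component of $H$. The equation for species $a$ is

$$
\big(ikv_1\psi_a-q_a\,\xi\cdot\mathsf e\big)\mu_a=h_a-\big((ikv_1+\Omega+L)g^\perp\big)_a .
$$

Test it against polynomials of degree at most three. All coefficients of the polynomial on the left are then $O((1+|k|)s)$. We read off the following quantities in turn:

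- the cubic part controls $k\tau$;
- the quadratic part controls $k\eta$;
- the value at $v=u$ then controls $k\alpha_a$, because $u_1\ne0$;
- the remainder controls $\mathsf e$, because $q_a\ne0$.

Thus

$$|k|\,\|\psi\mu\|+|\mathsf e|\le C(1+|k|)s .$$

Suppose $|k|\ge1$. Then $\|\psi\mu\|\le Cs$, and the two field equations give $|E|+|b|\le Cs$.

Suppose $|k|\le1$. Then $|\mathsf e|\le Cs$. The map $(E,b)\mapsto Ee_1+u\times b$ is injective for $b\perp e_1$. Indeed, the scalar product with $u$ determines $E$, and $u\times b$ determines $b$. Hence $\|W-n_\psi\|\le Cs$. It follows that $\|n_\psi\|\le C|\mathcal Mn_\psi|\le C(s+|\mathcal MW|)$.

In both cases $\|W\|\le C(s+|\mathcal MW|)$. Now use (4.1) and Young's inequality. ∎

Write

$$ik\mathbb A+\mathbb L=\mathbb M_k-\mathbb K,\qquad \mathbb M_k=\operatorname{diag}\big(ikv_1+\Omega+\mathcal B,\ 1+iku_1,\ 1-iku_1\big).\tag{4.2}$$

By Lemma 3(a), $\mathbb M_k^{-1}:Y^*_\theta\to Y_\theta$ is bounded uniformly in $k$ for $\theta\in I$. The operator $\mathbb K$ is independent of $k$ and equals $\mathcal K$ plus finite-rank terms. By (2.3), it is compact from $Y_\theta$ to $Y^*_{\theta'}$ for **all** $\theta,\theta'\in(0,1)$. There is an analogous splitting $\mathbb L^\dagger=\mathbb M_0^\dagger-\mathbb K^\dagger$, obtained by reversing the charges.

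**Lemma 6.** There is a real $\varphi\in Y_{1-\underline\theta}$ with $\mathbb L^\dagger\varphi=\mathbb Ar$. Moreover, $\nu:=\langle\mathbb Ar,\varphi\rangle>0$.

*Proof.* Let $\mathbb P$ be the orthogonal projection on $\mathcal N$. If $(\mathbb L^\dagger+\mathbb P)W=H$ with $W\in Y_{1/2}$ and $H\in Y^*_{1/2}$, then $\mathbb PW=\mathbb PH$. Lemma 5 with $\mathcal M=\mathbb P$ gives $\|W\|_{1/2}\le C\|H\|_{1/2,*}$.

By the Fredholm alternative, $(\mathbb L^\dagger+\mathbb P)\varphi=\mathbb Ar$ has a unique solution in $Y_{1/2}$. By (3.3), $\mathbb P\varphi=\mathbb P\mathbb Ar=0$. Then $\varphi=(\mathbb M_0^\dagger)^{-1}(\mathbb K^\dagger\varphi+\mathbb Ar)\in Y_{1-\underline\theta}$.

Let $g_\varphi$ be the kinetic component of $\varphi$. We have $\nu=\langle Lg_\varphi,g_\varphi\rangle\ge c\|g_\varphi^\perp\|^2_{1/2}$. Test the equation of species $a$ in $\mathbb L^\dagger\varphi=\mathbb Ar$ against $\xi_1(m_a|\xi|^2-5)$. This test function annihilates $\mu_a$ times any polynomial of degree at most two. We obtain $|\tau_r|\le C\|g^\perp_\varphi\|_{1/2}$, so $\nu\ge c\tau_r^2>0$. ∎

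Define

$$
\ell(H)=\nu^{-1}\langle H,\varphi\rangle,\qquad \mathcal N_1=\mathcal N+\operatorname{span}\{\varphi\},\qquad \kappa=-\frac{\ddot{\mathcal E}(t_0)}{3t_0\nu}>0.\tag{4.3}
$$

The functional $\ell$ is continuous on $Y^*_\theta$ for $\theta>\underline\theta$. For such $\theta$ and $W\in Y_\theta$, density of $C_c^\infty$ gives

$$\ell(\mathbb LW)=\nu^{-1}\langle\mathbb AW,r\rangle.\tag{4.4}$$

Apply $\ell$ to $\mathbb LU(t)=\mathcal H(U(t))$ and use (3.4). This gives $\ell(\mathcal H(U(t)))=\nu^{-1}\tau_r(\mathcal E(t)-\mathcal E(t_0))$. Comparing the coefficients of $(t-t_0)^2$ yields the second identity in

$$\ell(\mathbb Ar)=1,\qquad \ell\big(\mathcal H_2(r,r)\big)=\kappa.\tag{4.5}$$

**Lemma 7.** Let $\theta\in\{\theta_*/2,\theta_*/4\}$ and $\epsilon\le1$. Suppose $H\in\mathcal X^*_\theta$ and $H(x)\perp\mathcal N_1$ for all $x$. Then $\mathbb AW'+\mathbb LW=H$ has a unique solution $W=\mathcal SH$ in $\mathcal X_\theta$. It satisfies $\|\mathcal SH\|_{\mathcal X_\theta}\le C\|H\|_{\mathcal X_\theta^*}$, with $C$ independent of $\epsilon$.

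*Proof.* First fix $k\neq0$ and $\vartheta\in[2\underline\theta,\theta_*]$. Let $\mathcal MW$ be the list of pairings of $\mathbb AW$ with a basis of $\mathcal N_1$. By (3.3) and $\nu\ne0$, the map $\mathcal M$ is injective on $\mathcal N$.

Suppose $W\in Y_\vartheta$ and $(ik\mathbb A+\mathbb L)W=H\perp\mathcal N_1$. Pairing with $\mathcal N$ gives $\mathbb AW\perp\mathcal N$. Then (4.4) gives $\ell(\mathbb LW)=0$, so $\ell(\mathbb AW)=0$. Thus $\mathcal MW=0$.

If $H=0$, then $W=\mathbb M_k^{-1}\mathbb KW\in Y_{1/2}$, and Lemma 5 gives $W=0$. By the Fredholm alternative, the equation is uniquely solvable for every $H\in Y^*_\vartheta$.

Now take $H\perp\mathcal N_1$, and put $W_1=\mathbb M_k^{-1}H$ and $W_2=W-W_1$. Then $W_2=\mathbb M_k^{-1}\mathbb KW\in Y_{1/2}$, and

$$(ik\mathbb A+\mathbb L)W_2=\mathbb KW_1,\qquad \mathcal MW_2=-\mathcal MW_1 .$$

Lemma 5 gives $\|W_2\|_{1/2}\le C\|W_1\|_\vartheta$. Therefore $\|W\|_\vartheta\le C\|H\|_{\vartheta,*}$, uniformly in $k\ne0$.

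By this bound and uniqueness, the solution is weakly continuous in $k\neq0$, hence measurable. Plancherel's theorem now gives a bounded solution operator from $\{H\in L^2Y^*_\vartheta:H\perp\mathcal N_1\}$ to $L^2Y_\vartheta$. The solution is unique and satisfies $\mathbb AW\perp\mathcal N_1$.

The operator commutes with translations, which gives the derivative bounds. Finally, let $\zeta$ be a Lipschitz truncation of $X$. Then $\zeta W$ solves the equation with source $\zeta H+\zeta'\mathbb AW$. This source is orthogonal to $\mathcal N_1$ and is bounded in $L^2Y^*_{\theta/2}$ by $C\|H\|_{\mathcal X^*_\theta}$. Removing the truncation gives the bound on $XW$. ∎

## 5. Existence and uniqueness

In this section $\theta=\theta_*$ and $\chi=\tanh X$. Let $U_\pm=U(t_\pm)$ and

$$\bar U=\tfrac{1-\chi}2U_-+\tfrac{1+\chi}2U_+=-\epsilon\chi r+O(\epsilon^2).$$

We seek $U=\bar U+zr+W$, with $z$ scalar. Let $g_W$ be the kinetic component of $W$, and define

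$$H=\mathcal H(U)-\mathbb A\bar U'-\mathbb L\bar U,\qquad H^\flat=H-\ell(H)\mathbb Ar .$$

By (3.4) and $\mathcal E(t_-)=\mathcal E(t_+)$, we have $H\perp\mathcal N$. Hence $H^\flat\perp\mathcal N_1$. Since $\mathbb Lr=0$, equation (3.2) follows from

$$z'=\ell(H),\qquad z(0)=0,\qquad \mathbb AW'+\mathbb LW=H^\flat.\tag{5.1}$$

### 5.1 The sources

Put

$$H^\circ=H+(\mathcal V_Ug_W,0,0),\qquad f=\ell(H)+2\kappa\epsilon\chi z .$$

For $\delta\le1$, let $\mathcal O_\delta=\{(z,W):\|z\|_{\mathcal X}+\|W\|_{\mathcal X_\theta}\le\delta\epsilon\}$. We write $\Delta$ for the difference of a quantity at two points of $\mathcal O_\delta$, and set

$$D=\|\Delta z\|_{\mathcal X}+\|\Delta W\|_{\mathcal X_{\theta/2}} .$$

**Lemma 8.** On $\mathcal O_\delta$, with $C$ independent of $\epsilon$ and $\delta$,

$$\|H^\circ\|_{\mathcal X^*_\theta}+\|H\|_{\mathcal X^*_{\theta/2}}\le C\epsilon^2,\qquad 
\|\Delta H^\circ\|_{\mathcal X^*_{\theta/2}}+\|\Delta H\|_{\mathcal X^*_{\theta/4}}\le C\epsilon D,\tag{5.2}$$

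$$\|f(0,0)\|_{\mathcal X}\le C\epsilon^3,\qquad 
\|\Delta f\|_{\mathcal X}\le C\epsilon\Big(\|\Delta W\|_{\mathcal X_{\theta/2}}+(\delta+\epsilon)\|\Delta z\|_{\mathcal X}\Big).\tag{5.3}$$

*Proof.* **The residual.** Let $R=H(0,0)$. The expression $\mathcal H(\bar U)-\mathbb L\bar U$ is a polynomial in $\chi$ of degree at most four, with values in $Y^*_\theta$. It vanishes at $\chi=\pm1$. Its coefficient of $\chi^2$ is $\epsilon^2\mathcal H_2(r,r)+O(\epsilon^3)$, and its higher coefficients are $O(\epsilon^3)$. Also $\bar U'=-\kappa\epsilon^2(1-\chi^2)(r+O(\epsilon))$. Hence

$$R=\epsilon^2(1-\chi^2)\big(\kappa\mathbb Ar-\mathcal H_2(r,r)+O(\epsilon)\big),$$

where the error is a polynomial in $\chi$. So $\|R\|_{\mathcal X^*_\theta}\le C\epsilon^2$, and (4.5) gives $\|\ell(R)\|_{\mathcal X}\le C\epsilon^3$.

**Products.** For $\vartheta\in\{\theta,\theta/2\}$ and scalar functions $y$, we have

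$$
\begin{aligned}
\|Q(G,F)\|_{\mathcal X^*_\vartheta}&\le C\|G\|_{\mathcal X_\vartheta}\|F\|_{\mathcal X_\vartheta},\\
\|yF\|_{\mathcal X_\vartheta}&\le C\|y\|_{\mathcal X}\|F\|_{\mathcal X_\vartheta},\\
\|\mathcal VF\|_{\mathcal X^*_{\vartheta/2}}&\le C\|(E,b)\|_{\mathcal X}\|F\|_{\mathcal X_\vartheta}.
\end{aligned}\tag{5.4}
$$

To prove these, apply Leibniz's rule to the $l$-th derivative and use (2.1). If all derivatives fall on $F$, bound the first factor in $L^\infty_X$. Otherwise bound it in $L^2_X$, and use

$$\|\partial_X^iF\|_{L^\infty Y_{\vartheta/2^l}}\le C\|F\|_{\mathcal X_\vartheta}\qquad(i<l).$$

The weight $X$ may be placed on either factor.

The same proof allows one factor to be measured in $C^N_b$ instead, with values in $Y_{1/2}$ for a kinetic factor. This covers factors coming from $\bar U$. The third inequality has no loss of weight when $F$ is a scalar function of $X$ times a fixed element of $Y_{1/2}$. It also has no loss after the finite-rank operator $\Pi$ is applied.

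**Conclusion.** Let $V=zr+W$. Then $H-R=\mathcal H(\bar U+V)-\mathcal H(\bar U)$ is a sum of multilinear terms. Each has at least two factors of size $O(\epsilon)$, and at least one factor $V$. The only term that loses weight is $-\mathcal V_Ug_W$, and it is cancelled in $H^\circ$. This proves (5.2).

For (5.3), write

$$H-R=2\mathcal H_2(\bar U,V)+\mathcal H_2(V,V)+\text{terms of degree at least three}.$$

By (4.5), $2\ell(\mathcal H_2(-\epsilon\chi r,zr))=-2\kappa\epsilon\chi z$, which is cancelled in $f$. In each remaining term of $\Delta f$, the factors multiplying $\Delta z$ are $O(\epsilon^2+\delta\epsilon)$. Those multiplying $\Delta W$ are $O(\epsilon)$. ∎

### 5.2 The iteration

We define a map $(z,W)\mapsto(\hat z,\hat W)$ on $\mathcal O_\delta$ in three steps.

**Slow mode.** The scalar equation in (5.1) is $\kappa\epsilon(\partial_Xz+2\chi z)=f$. Accordingly, set

$$\hat z(X)=\frac1{\kappa\epsilon}\int_0^X\frac{\cosh^2Y}{\cosh^2X}f(Y)\,dY .$$

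The kernel is at most $4e^{-2|X-Y|}$. Young's inequality and the differential equation give $\|\hat z\|_{\mathcal X}\le C\epsilon^{-1}\|f\|_{\mathcal X}$.

**Prediction.** Set $\tilde W=(\tilde g,\tilde E,\tilde b)=\mathcal SH^\flat\in\mathcal X_{\theta/2}$. By (4.2),

$$(\mathcal T_0+\mathcal B)\tilde g=\big(\mathbb K\tilde W+H^\flat\big)_{\rm kin},\tag{5.5}$$

where the subscript denotes the kinetic component.

**Recovery of the weight.** Set $\hat W=(\hat g,\tilde E,\tilde b)$, where

$$(\mathcal T_0+\mathcal V_U+\mathcal B)\hat g=\big(\mathbb K\tilde W+H^\circ-\ell(H)\mathbb Ar\big)_{\rm kin}.\tag{5.6}$$

Neither $\bar U$ nor $r$ has an electric component. So the electric field of $U$ satisfies

$$\int|E|\,dx\le C\epsilon^{-1}\|\langle X\rangle E\|_{L^2}\le C\delta .$$

For small $\delta$ and $\epsilon$, Lemma 3(c) therefore applies to (5.6). Since $\mathbb K$ gains velocity decay, Lemmas 7 and 8 bound the right side of (5.6) by $C\epsilon^2$ in $\mathcal X^*_\theta$. Hence

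$$\|\hat W\|_{\mathcal X_\theta}\le C\epsilon^2.\tag{5.7}$$

Now subtract two copies of (5.6). The difference of the right sides is at most $C\epsilon D$ in $\mathcal X^*_{\theta/2}$, by (5.2) and Lemma 7 at $\theta/4$. There is one extra source, $-(\Delta\mathcal V_U)\hat g$, with $\hat g$ taken at one of the two points. By (5.4) and (5.7), it is at most $C\epsilon^2D$ in the same space. Lemma 3(c) gives

$$\|\Delta\hat W\|_{\mathcal X_{\theta/2}}\le C\epsilon D.\tag{5.8}$$

Fix $\delta$ small. For small $\epsilon$, (5.3) gives

$$
\begin{aligned}
\|\Delta\hat z\|_{\mathcal X}&\le\tfrac14\|\Delta z\|_{\mathcal X}+C\|\Delta W\|_{\mathcal X_{\theta/2}},\\
\|\hat z\|_{\mathcal X}&\le C\epsilon^2+\tfrac14\|z\|_{\mathcal X}+C\|W\|_{\mathcal X_\theta}.
\end{aligned}\tag{5.9}
$$

Consider the set

$$\mathfrak B=\big\{\|z\|_{\mathcal X}\le\delta\epsilon/2,\ \ \|W\|_{\mathcal X_\theta}\le\epsilon^{3/2}\big\}$$

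with the metric $\|\Delta z\|_{\mathcal X}+\epsilon^{-1/2}\|\Delta W\|_{\mathcal X_{\theta/2}}$. It is complete, because closed balls of $\mathcal X_\theta$ are weakly compact. By (5.7)–(5.9), the map is a contraction of $\mathfrak B$ into itself for small $\epsilon$.

The same estimates show that every fixed point in $\mathcal O_\delta$ satisfies

$$\|z\|_{\mathcal X}+\|W\|_{\mathcal X_\theta}\le C\epsilon^2,\tag{5.10}$$

and so lies in $\mathfrak B$. Thus there is exactly one fixed point in $\mathcal O_\delta$.

At the fixed point, $\hat g=g_W$. Subtracting (5.5) from (5.6) gives $(\mathcal T_0+\mathcal B)(g_W-\tilde g)=0$. Lemma 3(b), with $E=0$ and $b=0$, gives $g_W=\tilde g$. Hence $W=\tilde W$ and (5.1) holds. By Lemma 4 we have a solution of (1.1).

Finally, $(F-\bar F,E,B-\bar B)$ differs from $U-\bar U$ by

$$\Big(\varpi(U)-\tfrac{1-\chi}2\varpi(U_-)-\tfrac{1+\chi}2\varpi(U_+)\Big)(g_*,0,0).\tag{5.11}$$

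This is $O(\epsilon^2)$ in $\mathcal X_\theta$ whenever $\|(E,B-\bar B)\|_{\mathcal X}\le\epsilon$. So (5.10) gives the estimate in part 1. The other assertions of part 1 follow from the Sobolev and Cauchy–Schwarz inequalities in $X$, and from $\rho=E'$.

### 5.3 Uniqueness

Let $U$ come from a solution as in part 2. By (5.11), $\|U-\bar U\|_{\mathcal X_\theta}\le C(\delta_0+\epsilon)\epsilon$. Hence

$$\ell\big(\mathbb A(U(X)-\bar U(0))\big)=-\epsilon\big(\tanh X+O(\delta_0+\epsilon)\big).$$

This function vanishes at some $X_0=O(\delta_0+\epsilon)$. Translate $U$ by $X_0$, and put

$$V=U-\bar U,\qquad z=\ell(\mathbb AV),\qquad W=V-zr .$$

Then $z(0)=0$. If $\delta_0$ and $\epsilon$ are small, $(z,W)\in\mathcal O_\delta$.

By Lemma 4, $\mathbb AV'+\mathbb LV=H\perp\mathcal N$. Since $V$ decays, $\mathbb AV\perp\mathcal N$. Then (4.4) gives $z'=\ell(H)$, so $(z,W)$ solves (5.1). By the uniqueness statements in Lemmas 7 and 3, it is a fixed point of the iteration. This proves part 2.

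### 5.4 Uniformity of the constants

The only constant obtained by a compactness argument is the one in (2.5). After a translation and dilation of $v$, changing the sonic state only multiplies each term of (2.6), as a form in $g/\mu$, by a positive continuous factor. So that constant is locally uniform.

The Fredholm alternative was used only for existence. All other bounds, including those for $\varphi$ and $\nu$, come from the displayed estimates and from finite-dimensional maps depending continuously on the state. They are therefore locally uniform as well.

## 6. Positivity

**Proposition 9.** Let $f\in C^1(\mathbb R;Y_\theta)$ be a scalar solution of

$$v_1\partial_xf+Z\cdot\nabla f=\nabla\cdot(\mathsf D\nabla f-\mathsf df).\tag{6.1}$$

Assume that:

- $\nabla\cdot Z=0$ and $|Z|\le C(1+|v|)$;
- $\mathsf D$ and $\mathsf d$ are bounded, and $\mathsf D$ is locally uniformly positive definite;
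- $f$ converges in $Y_\theta$ to nonnegative limits as $x\to\pm\infty$;
- $\int f(x,v)\,dv>0$ for every $x$.

Then $f>0$ almost everywhere.

*Proof.* **Step 1: the parts $f^\pm=\max(\pm f,0)$ solve (6.1).** For $\lambda>0$, let $\beta_\lambda\in C^{1,1}$ vanish on $[0,\infty)$ and satisfy $\beta_\lambda''=\lambda^{-1}1_{(-\lambda,0)}$. Then $0\le\beta_\lambda(f)\le f^-$, and $\beta_\lambda(f)\to f^-$ as $\lambda\to0$. The chain rule gives

$$
(v_1\partial_x+Z\cdot\nabla)\beta_\lambda(f)-\nabla\cdot\big(\beta_\lambda'(f)(\mathsf D\nabla f-\mathsf df)\big)=-\omega_\lambda+\beta_\lambda''(f)f\,\mathsf d\cdot\nabla f,\tag{6.2}
$$

where $\omega_\lambda=\beta''_\lambda(f)\,\mathsf D\nabla f\cdot\nabla f\ge0$.

The last term of (6.2) is bounded by $C1_{\{-\lambda<f<0\}}|\nabla f|$. It therefore tends to zero in $L^1([-R,R]\times\mathbb R^3)$. Integrate (6.2) over this slab, which the Gaussian decay in $v$ permits. We get

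$$
\limsup_{\lambda\to0}\int_{-R}^R\!\int\omega_\lambda\,dv\,dx\ \le\ \sum_\pm\int|v_1|\,f^-(\pm R,v)\,dv .
$$

The left side is nonnegative and nondecreasing in $R$. The right side tends to zero as $R\to\infty$. Hence the left side is zero for every $R$.

Letting $\lambda\to0$ in (6.2) shows that $f^-$ solves (6.1) weakly. So does $h=f^+=f+f^-$.

**Step 2: the set $\{h>0\}$ does not depend on $v$.** Let $\gamma_\lambda=\log(1+h/\lambda)$ and $\zeta\in C_c^\infty(\mathbb R^4)$. Since $h\in H^1_{\rm loc}(\mathbb R^4)$, we may test its equation with $\zeta^2/(h+\lambda)$. This gives

$$
\iint\zeta^2(v_1\partial_x+Z\cdot\nabla)\gamma_\lambda=\iint\Big(\mathsf D\nabla\gamma_\lambda-\frac{h}{h+\lambda}\mathsf d\Big)\cdot\big(\zeta^2\nabla\gamma_\lambda-2\zeta\nabla\zeta\big).
$$

Integrate by parts on the left and use Young's inequality on the right. For $\lambda<\frac12$,

$$
\iint\zeta^2|\nabla\gamma_\lambda|^2\le C_\zeta\Big(1+\iint_{\operatorname{supp}\zeta}\gamma_\lambda\Big)\le C'_\zeta|\log\lambda| .
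$$

The functions $\gamma_\lambda/|\log\lambda|$ converge to $1_{\{h>0\}}$ in $L^1_{\rm loc}$. By the last estimate, their $v$-gradients tend to zero in $L^2_{\rm loc}$. Thus $\nabla_v1_{\{h>0\}}=0$.

So for almost every $x$, either $f(x,\cdot)>0$ almost everywhere or $f(x,\cdot)\le0$ almost everywhere. The second case contradicts $\int f\,dv>0$. ∎

**Proof of part 3 of the theorem.** The solution of §5 satisfies $\sup_x[F-\mu]\le C\epsilon$. By Lemma 1, $\mathsf D_a[F]$ and $\mathsf d_a[F]$ are bounded, and $\mathsf D_a[F]\ge\frac c2\sigma$. Also $\int F_a\,dv\ge n_a^0-C\epsilon>0$. Apply Proposition 9 to each $F_a$, with $Z=\frac{q_a}{m_a}(Ee_1+v\times B)$. ∎

**Proof of Corollary A.** Take $B_1=0$ and $u^0=t_0e_1$. Then (1.2) are the Euler fluxes, and (1.3) says $t_0^2=5p/(3\varrho)$. The elements $r$, $g_*$, $\varphi$ and $\bar U$ are invariant under rotations about $e_1$, so the iteration commutes with these rotations. Its unique fixed point is therefore invariant, which forces $b\equiv0$.

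Thus $(F,E)$ is a steady solution of the Vlasov–Poisson–Landau system. That system is invariant under Galilean transformations and reflections, which gives the travelling waves. ∎

**Proof of Corollary B.** Theorem 1.1 of [ABN] gives a smooth solution of $(v_1-s_0)\partial_xF=Q(F,F)$ with Maxwellian limits. It is the sum of a lifted Navier–Stokes profile of amplitude $O(\epsilon)$ and a remainder of size $O(\epsilon^2)$ in a Gaussian-weighted $H^8_{x,v}$ norm. So it is uniformly $O(\epsilon)$-close to a fixed Maxwellian in the norm $[\,\cdot\,]$. After the shift $v_1\mapsto v_1-s_0$, Lemma 1 verifies the hypotheses of Proposition 9 with $Z=0$. ∎
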